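\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Leb}{\mathrm{Leb}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Restricted projections in unbounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a restricted projection theorem for the moment curve whose error term is polynomial in the ambient dimension. Namely, we show that if a set of polynomials has dimension $\alpha\le s$ down to scale $\delta$, then so does the set of their first $s$ Taylor coefficients at a typical point, even when the degree is as large as $(\log 1/\delta)^{1/8-\epsilon}$. This gives a Marstrand theorem for infinite-dimensional families of analytic functions with tangencies of unbounded order. The proof uses Shannon entropy, interpolation and an elementary estimate for lines in the plane.
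\end{abstract}

\maketitle

\section{Introduction}

A basic principle of fractal geometry is that a typical projection of a set is as large as it can be. Its first instance is Marstrand's theorem \cite{M}: if $A\subset\R^2$ is a Borel set, then
\[
\dim\{a_0+a_1x:(a_0,a_1)\in A\}=\min(1,\dim A)
\]
for almost every $x$. Here and below, $\dim$ is Hausdorff dimension. We may regard $A$ as a set of affine functions, and the projection as evaluation at $x$. The proof rests on the fact that two distinct affine functions are never tangent. It extends to any family of functions with this \emph{transversality} property \cite{PoS,So,PS}.

Transversality fails already for quadratic polynomials. Let $\cP_D$ be the space of real polynomials of degree less than $D$. We identify it with $\R^D$ by taking coefficients, and give it the maximum norm. For a smooth function $f$, write
\[
f_l=\frac{f^{(l)}}{l!},\qquad J_x^sf=\big(f_0(x),\dots,f_{s-1}(x)\big).
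\]
On $\cP_D$, the maps $J_x^s$ are, up to a choice of coordinates, the projections to the osculating spaces of the moment curve. They form a single curve in the space of all projections, and are therefore called a restricted family.

F\"assler and Orponen \cite{FO} conjectured that Marstrand's theorem holds for such families in $\R^3$. This was proved for projections to lines in \cite{KOV,PYZ}, and for projections to planes in \cite{G6}. Gan, Guo and Wang \cite{GGW} then treated every fixed dimension: for a Borel set $A\subset\cP_D$ and almost every $x$, one has $\dim J_x^sA=\min(s,\dim A)$. Their proof uses the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. Zahl \cite{Z} has a different approach to the case $s=1$. Discretized forms of these results are a main tool in the effective theory of unipotent flows \cite{LMW}.

In these works the order of tangency is bounded in advance. At scale $\delta$ they lose a factor $C_{D,\epsilon}\delta^{-\epsilon}$, with a constant that is not made explicit. For an infinite-dimensional family, however, the relevant degree may grow as $\delta\to0$, and then the dependence on $D$ is the whole problem.

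In this paper we show that the logarithm of the loss is polynomial in $D$. All logarithms are to base $2$. Let $N_n(S)$ be the number of half-open dyadic cubes of side $2^{-n}$ that meet $S$. For $Z\subset\cP_D\times[0,1)$, let $Z_x=\{f:(f,x)\in Z\}$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n,D\ge2$ and $1\le s\le D$ be integers, and let $0\le\alpha\le s$ and $K,L\ge0$. Let $\nu$ be a Borel probability measure on the closed unit ball of $\cP_D$ such that
\begin{equation}\label{eq:frostman}
\nu(Q)\le 2^{K-\alpha m}
\end{equation}
for every dyadic cube $Q$ of side $2^{-m}$, $0\le m\le n$. Then for every Borel set $Z\subset\cP_D\times[0,1)$ with $(\nu\times\Leb)(Z)\ge2^{-L}$, there is an $x$ such that
\[
\log N_n(J_x^sZ_x)\ \ge\ \alpha n-K-C\,D^{7/3}(L+D\log n)^{1/3}\,n^{2/3}.
\]
\end{thm}

In particular, the same lower bound holds for $J_x^s(\operatorname{supp}\nu)$ at all $x$ outside a set of measure $2^{-L}$. When $L=O(\log n)$, the error term is $o(n)$ throughout the range $D\le n^{1/8-\epsilon}$. For fixed $D$ one recovers the theorem of \cite{GGW} for the moment curve. What is new is the uniformity, which allows us to pass to infinite dimensions.

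\begin{thm}\label{thm:analytic}
Let $(\Omega,d)$ be a compact metric space of diameter at most $1$. Let $(f^\omega)_{\omega\in\Omega}$ be a uniformly bounded family of holomorphic functions on a neighborhood of $[0,1]$, real on $[0,1]$ and depending continuously on $\omega$. Suppose there are $B\ge1$ and $0\le\kappa<1/8$ such that
\begin{equation}\label{eq:tangency}
\sup_I|f^\omega-f^{\omega'}|\ \ge\ d(\omega,\omega')\,\big(|I|/2\big)^{B(1+\log 1/d(\omega,\omega'))^\kappa}
\end{equation}
for all $\omega\ne\omega'$ and all intervals $I\subset[0,1]$. Then for every Borel set $A\subset\Omega$, every $s\ge1$ and almost every $x\in[0,1]$,
\[
\dim\{J_x^sf^\omega:\omega\in A\}\ \ge\ \min(s,\dim A).
\]
\end{thm}

Thus two functions at distance $\delta$ may be tangent to order $(\log1/\delta)^\kappa$. We give two applications.

\begin{cor}\label{cor:entire}
Let $\gamma>8$, and let $\Omega$ be the set of entire functions $\sum a_kx^k$ with real coefficients $|a_k|\le2^{-1-k^\gamma}$, with the maximum norm on coefficients. Then for every Borel set $A\subset\Omega$ and every $s\geq 1$, we have $\dim J_x^sA=\min(s,\dim A)$ for almost every $x\in[0,1]$.
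\end{cor}

\begin{cor}\label{cor:digits}
Let $\Sigma\subset\R$ be finite. Give the space of sequences $(\omega_k)_{k\ge0}$ in $\Sigma$ the metric $d(\omega,\omega')=2^{-\min\{k:\omega_k\ne\omega_k'\}}$. Then for every Borel set $A$ of sequences and almost every $\lambda\in(0,1)$,
\[
\dim\Big\{\sum_k\omega_k\lambda^k:\omega\in A\Big\}=\min\Big(1,\frac{\dim A}{\log1/\lambda}\Big).
\]
\end{cor}

The formula in Corollary \ref{cor:digits} is classical on intervals of transversality. Beyond them, its analogues are known for self-similar measures \cite{Ho} and for images of ergodic measures \cite{JR}, with smaller exceptional sets. Here $A$ need not have any invariance. The tangencies in this corollary have bounded order, so that unlike Corollary \ref{cor:entire} it does not really require growing degree.

We do not determine the optimal dependence on $D$. Some power of $D$ must be lost. Indeed, let $g$ be the multiple of $(x-\frac12)^{D-1}$ of norm one, and let $\nu$ be uniform on $\{cg:0\le c<1\}$. Then \eqref{eq:frostman} holds with $K=0$ and $\alpha=1$, while $|g|\le2^{1-D}$ on $[0,1]$. So the conclusion fails once $D$ is comparable to $n$. We do not know whether, for fixed $s$, an error term $o(n)$ is possible whenever $D=o(n)$ and $L=O(1)$.

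\subsection{Necessary background}
We use Shannon entropy $H$, mutual information $I(\cdot\,;\cdot)$ and the chain rule freely. Entropies are taken only of variables with finitely many values, though we may condition on a continuous variable. Implied constants are absolute in Sections \ref{sec:affine} and \ref{sec:poly}.

Suppose that $X$ takes finitely many values, and that $t\in[0,1)^k$ has a density $\rho(\cdot|X)$ given $X$. Put
\[
\Delta(t|X)=\E\log\rho(t|X).
\]
This is an average of relative entropies, so it is nonnegative. If $X'$ is a function of $X$, then
\begin{equation}\label{eq:info}
I(X;t\mid X')=\Delta(t|X)-\Delta(t|X')\le\Delta(t|X).
\end{equation}

The following lemma says that a value at a random point carries at least its share of the entropy of a polynomial. It is a Shannon form of the ``subcritical'' projection estimates obtained by submodularity in \cite{BH}. Write $\lfloor P\rfloor$ for the vector of integer parts of the coefficients of $P$.

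\begin{lem}\label{lem:interp}
Let $X$ take finitely many values, and let $P\in\cP_D$ and $X'$ be functions of $X$. Let $t\in[0,1)$ satisfy $\Delta(t|X)\le\Lambda$, where $\Lambda\ge1$. Then
\[
H(\lfloor P\rfloor\mid X')\le D\,H(\lfloor P(t)\rfloor\mid t,X')+O(D^2\Lambda),
\]
with an absolute implied constant.
\end{lem}

\begin{proof}
Given $X$, take independent copies $\mathbf t=(t_1,\dots,t_D)$ of $t$. By \eqref{eq:info}, $I(X;\mathbf t\mid X')\le D\Lambda$. Hence
\[
H(\lfloor P\rfloor\mid X')\le D\Lambda+D\,H(\lfloor P(t)\rfloor\mid t,X')+H\big(\lfloor P\rfloor\,\big|\,\mathbf t,(\lfloor P(t_k)\rfloor)_k\big).
\]
Let $\mathcal V$ be the Vandermonde matrix of $\mathbf t$. The unit cubes that meet the $\mathcal V$-preimage of a unit cube all lie in the preimage of a cube of side $2D+1$. There are therefore at most $(2D+1)^D/|\det \mathcal V|$ of them, and the last entropy is at most
\[
D\log(2D+1)+\binom D2\,\E\log\frac1{|t_1-t_2|}.
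\]
By Jensen's inequality,
\[
\E\log\frac{|t_1-t_2|^{-1/2}}{\rho(t_1|X)}\le\log\E\int_0^1|u-t_2|^{-1/2}\,du=O(1).
\]
Thus $\E\log|t_1-t_2|^{-1}\le2\Lambda+O(1)$, and the lemma follows.
\end{proof}

In Section \ref{sec:analytic} we also need Frostman's lemma in metric spaces.

\begin{thm}[\cite{How}]\label{thm:frostman}
Let $A$ be a Borel subset of a compact metric space, and let $0<\alpha<\dim A$. Then some compact subset of $A$ carries a probability measure that gives mass $O(\rho^\alpha)$ to every ball of radius $\rho$.
\end{thm}

Our proof compares entropies across scales, in the spirit of \cite{HS}. Suppose that the values $f(x)$ fail to fill out some block of binary digits. In Section \ref{sec:affine} we show that, for affine functions, the value then determines the leading digits of the slope. In Section \ref{sec:poly} we apply this to a polynomial on intervals around $x$ of many different lengths, always with the \emph{same} block of digits. The information that this block supplies forms a telescoping sum, which is bounded by the length of the block. Lemma \ref{lem:interp} multiplies each term by $D$, but these losses add rather than compound. It follows that $f(x)$ nearly determines $f$ down to the scale of the block. Section \ref{sec:analytic} treats analytic families.

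\section{The case of affine functions}\label{sec:affine}

The only geometric input is the following. It is C\'ordoba's $L^2$ argument \cite{C}, applied to the lines crossing a fixed line, as in Wolff's hairbrush construction \cite{W}.

\begin{prop}\label{prop:lines}
Let $0<\delta\le\frac12$ and $0<\eta,\theta\le1$. Let $\mathcal L$ be a finite family of affine functions, each $\ell\in\mathcal L$ being equipped with a set $E_\ell\subset[0,1)$ of measure at least $\eta$. Suppose that for every $t$ the set $\{\ell(t):t\in E_\ell\}$ is covered by $M$ intervals of length $\delta$. Given an affine function $\ell_0$, let $B(\ell_0)$ be the set of $t\in[0,1)$ for which some $\ell\in\mathcal L$ satisfies
\[
|\ell(t)-\ell_0(t)|\le\delta\quad\text{and}\quad|\ell'-\ell_0'|\ge\theta.
\]
Then
\[
|B(\ell_0)|=O\Big(\frac{M\delta\log(1/\delta)}{\theta\eta^2}\Big).
\]
\end{prop}

\begin{proof}
Subtracting $\ell_0$ from every function, we may assume that $\ell_0=0$. Let $t_1<\dots<t_N$ be a maximal $4\delta/\theta$-separated subset of $B(0)$. Then $|B(0)|\le8N\delta/\theta$ and $N\le1/\delta$. Choose $\ell_k\in\mathcal L$ with $|\ell_k(t_k)|\le\delta$ and $|\ell_k'|\ge\theta$.

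For $k\ne l$ we have
\[
|\ell_k(t_l)-\ell_l(t_l)|\ge\theta|t_k-t_l|-2\delta\ge(4|k-l|-2)\delta .
\]
So if $|\ell_k-\ell_l|\le\delta$ somewhere on $[0,1)$, then $|\ell_k'-\ell_l'|\ge|k-l|\delta$. The subset of $[0,1)$ on which $|\ell_k-\ell_l|\le\delta$ therefore has measure at most $2/|k-l|$.

By the Cauchy--Schwarz inequality, for every $t$,
\[
\big(\#\{k:t\in E_{\ell_k}\}\big)^2\le M\,\#\{(k,l):|\ell_k(t)-\ell_l(t)|\le\delta\}.
\]
Integrating in $t$, and using the Cauchy--Schwarz inequality again on the left, we get $(N\eta)^2=O(MN\log(1/\delta))$. This bounds $N$ as required.
\end{proof}

\section{The general polynomial case}\label{sec:poly}

We now prove Theorem \ref{thm:main}. We may assume that $\nu$ has finite support. Indeed, round the coefficients of each polynomial down to $2^{-n-D}\Z$. This preserves \eqref{eq:frostman}, and moves each coordinate of $J_x^sf$ by at most $2^{-n}$. Replace $Z$ by the set of pairs $(\bar f,x)$ such that the polynomials in $Z_x$ rounding to $\bar f$ have positive measure. The measure of $Z$ does not decrease, and $N_n(J_x^sZ_x)$ grows by a factor of at most $3^s$. We now also have $Z\subset\operatorname{supp}\nu\times[0,1)$.

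Put
\[
V=\max_x\log N_n(J_x^sZ_x),\qquad\Lambda=L+5D\log n,\qquad \mathcal E=D^{7/3}\Lambda^{1/3}n^{2/3}.
\]
We must show that $V\ge\alpha n-K-O(\mathcal E)$. We may assume that $V\le Dn$, and that $Dn\ge C_0\mathcal E$ for a large absolute constant $C_0$, since otherwise there is nothing to prove. Define
\[
r=\lceil D^2\Lambda n/\mathcal E\rceil,\qquad w=Dr,\qquad W=\lceil \mathcal E/D^3\rceil .
\]
Since $\mathcal E^3=D^7\Lambda n^2$, we have $r\ge C_0D\Lambda$ and $W/w\ge Dn/(2\mathcal E)\ge C_0/2$. Consequently
\begin{equation}\label{eq:params}
C_0D^2\Lambda\le w\le\frac W4,\qquad W\le n,\qquad D^3W+\frac{D^2\Lambda n}r+\frac{D^2rn}W=O(\mathcal E).
\end{equation}

\subsection{Profiles}
For $m\in\Z$ write $[u]_m=\lfloor2^mu\rfloor$. If $m\le m'$, then $[u]_{m'}$ determines $[u]_m$, and given $[u]_m$ it takes at most $2^{m'-m}$ values. A \emph{profile} is a vector of integers $p=(p_0,p_1,\dots)$, of length $s$ or $D$. We put
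\[
[f]_{x,p}=\big([f_l(x)]_{p_l}\big)_l .
\]
Thus $p$ prescribes the precision to which each Taylor coefficient at $x$ is recorded. We say that $p$ has \emph{slope at most $j$} if $p_l-p_{l+1}\le j$ for all $l$. We will often use Taylor's formula
\begin{equation}\label{eq:taylor}
f_l(x)=\sum_{l\le k<D}\binom kl f_k(y)(x-y)^{k-l},\qquad\text{where }\sum_{l\le k<D}\binom kl\le2^D.
\end{equation}

\begin{lem}\label{lem:base}
Suppose that $p\in\Z^D$ has slope at most $j$, and that $|x-y|\le2^{-j}$. Given $x$, $y$ and $[f]_{y,p}$, there are at most $2^{2D^2}$ possibilities for $[f]_{x,p}$.
\end{lem}

\begin{proof}
If $v$ is the difference of two polynomials with the same data at $y$, then $|v_k(y)|\le2^{-p_k}$ for all $k$. By \eqref{eq:taylor}, $|v_l(x)|\le2^{D-p_l}$. So each of the $D$ coordinates takes at most $2^D+1$ values.
\end{proof}

For $m\in\Z^s$, put $d_l=m_l-m_{l+1}$ for $0\le l\le s-2$, together with $d_{-1}=-\infty$ and $d_{s-1}=+\infty$. Call $m$ \emph{admissible} if $m_l\le n$ for all $l$ and the sequence $d_l$ is nondecreasing. An index $0\le i<s$ is a \emph{corner} if $d_i-d_{i-1}\ge2W$. Let $m^{(i)}$ be obtained from $m$ by subtracting $W$ from $m_i$. If $m$ is admissible and $i$ is a corner, then $m^{(i)}$ is admissible. Finally, put
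\[
|m|=\sum_{l<s}(n-m_l),\qquad\chi=1-\frac{2w}W\ \ge\ \frac12 .
\]

The next lemma locates the blocks of digits that are not filled out.

\begin{lem}\label{lem:profile}
There are an admissible profile $m$ with $|m|\le4Dn$, and a Borel set $Z'\subset Z$ with $(\nu\times\Leb)(Z')\ge2^{-\Lambda}$, such that the following hold for every $x$.
\begin{enumerate}
\item[(a)] The vector $[f]_{x,m}$ takes at most $2^{V+1-\chi|m|}$ values on $Z'_x$.
\item[(b)] If $i$ is a corner, then among the $f\in Z'_x$ with a given value of $[f]_{x,m^{(i)}}$, the integer $[f_i(x)]_{m_i}$ takes at most $2^{W-2w}$ values.
\end{enumerate}
\end{lem}

\begin{proof}
For $(f,x)\in Z$ and admissible $m$, let
\[
\sigma_m(f,x)=-\log\frac{\nu\{g\in Z_x:[g]_{x,m}=[f]_{x,m}\}}{\nu(Z_x)}\ \ge\ 0 .
\]
By the definition of $V$, we have $\sigma_{(n,\dots,n)}\le V+1$ on at least half of $Z$. At each such point, choose an admissible $m$ minimizing $\sigma_m+\chi|m|$, breaking ties in a fixed order. The minimum is at most $V+1$, so $|m|\le4Dn$. Hence at most $(4Dn+1)^D$ profiles occur. One of them is chosen on a set $Z'$ of measure at least $2^{-L-1}(4Dn+1)^{-D}\ge2^{-\Lambda}$.

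On $Z'$ we have $\sigma_m\le V+1-\chi|m|$, which gives (a). If $i$ is a corner, minimality gives $\sigma_m\le\sigma_{m^{(i)}}+\chi W$ on $Z'$. So every cell of the finer partition of $Z_x$ that meets $Z'_x$ has at least a fraction $2^{-\chi W}$ of the mass of the coarser cell containing it. This gives (b).
\end{proof}

From now on $m$ is fixed, and $(f,x)$ is a random pair whose law is $\nu\times\Leb$ conditioned on $Z'$. Its density with respect to $\nu\times\Leb$ is at most $2^\Lambda$. For an integer $j\ge0$, write $x=y+2^{-j}t$ with $y\in2^{-j}\Z$ and $t\in[0,1)$. The chain rule for relative entropy gives
\begin{equation}\label{eq:uniform}
\Delta(t\mid f,y)\le\Lambda .
\end{equation}

For integers $0\le j\le n$, define a profile $p(j)\in\Z^D$ and its entropy by
\[
p_l(j)=\max_{0\le k\le\min(l,s-1)}\big(m_k-(l-k)j\big),\qquad h(j)=H\big([f]_{x,p(j)}\mid x\big).
\]
Roughly speaking, $h(j)$ is the entropy of the functions $f_0,\dots,f_{s-1}$, to the precisions given by $m$, on an interval of length $2^{-j}$ around $x$. Since $0\le p_l(j)-p_l(j+1)\le D$, we have
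\begin{equation}\label{eq:lip}
0\le h(j)-h(j+1)\le D^2 .
\end{equation}
The main point is that $h$ is almost constant.

\begin{prop}\label{prop:barrier}
We have $h(0)-h(n)=O(D^3W+D^2\Lambda n/r)$.
\end{prop}

Let us first see that this suffices.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each $l$, either $l<s$ and $p_l(n)=m_l$, or else $p_l(n)\le0$. In the second case $[f_l(x)]_{p_l(n)}$ takes at most $2^{D+2}$ values, because $|f_l(x)|\le2^D$. So Lemma \ref{lem:profile}(a) gives
\begin{equation}\label{eq:hn}
h(n)\le V-\chi|m|+O(D^2).
\end{equation}

Let $m^*=\max_lm_l$, and let $Q$ be the dyadic cube of side $2^{-m^*}$ that contains $f$. We claim that
\[
H(Q\mid x)\ge\alpha m^*-K-\Lambda .
\]
This is trivial if $m^*<0$. Otherwise the joint density $\rho(Q,x)$ is at most $2^{\Lambda+K-\alpha m^*}$, by \eqref{eq:frostman}. The claim follows, since $H(Q\mid x)=-\E\log\rho(Q,x)+\E\log\rho(x)$ and the density $\rho(x)$ of $x$ satisfies $\E\log\rho(x)\ge0$.

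The profile $p(0)$ has slope at most $0$. It satisfies $m_l\le p_l(0)\le m^*$ for $l<s$, and $p_l(0)=m^*$ for $l\ge s$. Moving the base point from $x$ to $0$ by Lemma \ref{lem:base}, we find
\[
H(Q\mid x)\le h(0)+2D^2+\sum_{l<s}(m^*-m_l)=h(0)+2D^2+|m|-s(n-m^*).
\]
Combining these bounds with \eqref{eq:hn} and Proposition \ref{prop:barrier} yields
\[
V\ge\alpha m^*+s(n-m^*)-K-(1-\chi)|m|-O\big(D^3W+D^2\Lambda n/r\big).
\]
Here $\alpha m^*+s(n-m^*)\ge\alpha n$ and $(1-\chi)|m|\le8D^2rn/W$. The theorem now follows from \eqref{eq:params}.
\end{proof}

\subsection{The contribution of one corner}
It remains to prove Proposition \ref{prop:barrier}. The intervals $[d_{i-1},d_i]\cap[0,n]$, $0\le i<s$, cover $[0,n]$ and have disjoint interiors. Fix a nonempty one, say $[a,b]$. It suffices to show that
\begin{equation}\label{eq:corner}
h(a)-h(b)=O\big(D^2W+D^2\Lambda(b-a)/r\big).
\end{equation}

For $j\in[a,b]$, the sequence $m_k+kj$ is nondecreasing up to $k=i$ and nonincreasing afterwards. Hence $p_l(j)=m_l$ for $l\le i$, and $p_l(j)=m_i-(l-i)j$ for $l\ge i$. If $i=D-1$, then $h$ is constant on $[a,b]$. If $b-a\le4W$, then \eqref{eq:corner} follows from \eqref{eq:lip}. So we assume that $i\le D-2$ and $b-a>4W$. In particular, $i$ is a corner.

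For every integer $j$, define a profile $q=q(j)\in\Z^D$ by
\[
q_l=m_l\quad(l<i),\qquad q_l=m_i-2W-(l-i)j\quad(l\ge i),
\]
and put
\[
\cG_j=\big(x,[f]_{x,q(j)}\big),\qquad Y=[f_i(x)]_{m_i},\qquad T_j=[f_{i+1}(x)]_{q_{i+1}(j)+w}.
\]
Note that $\cG_{j-1}$ determines $\cG_j$, and that $\cG_{j-w}$ determines $T_j$. The variable $Y$ does not depend on $j$, and it adds $2W$ digits to $\cG_j$.

In the next two lemmas we assume that
\begin{equation}\label{eq:range}
a+2W\le j\le b-2W .
\end{equation}
Then $q$ has slope at most $j$. Moreover, $q_l\ge m_l$ for $i<l<s$, because $m_l\le m_i-(l-i)d_i$.

\begin{lem}\label{lem:slope}
We have $H(T_j\mid\cG_j,Y)=O(D^2)$.
\end{lem}

\begin{proof}
Let $q'$ agree with $q$, except that $q'_i=m_i-W$. This profile has slope at most $j+W$. Write $x=y+2^{-j-W}t$ with $y\in2^{-j-W}\Z$ and $t\in[0,1)$, and let $F=[f]_{y,q'}$. The pair $(\cG_j,Y)$ determines $x$ and $[f]_{x,q'}$, so $H(F\mid\cG_j,Y)\le2D^2$ by Lemma \ref{lem:base}. It therefore suffices to prove that
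\begin{equation}\label{eq:decode}
H(T_j\mid x,F,Y)=O(1).
\end{equation}

Fix values of $y$ and $F$. Let $\mathcal A$ be the set of polynomials in $\operatorname{supp}\nu$ with these data, and fix $g\in\mathcal A$. For $f\in\mathcal A$, put $u=f-g$ and
\[
\ell_f(t)=2^{m_i-W}u_i(y)+(i+1)2^{q_{i+1}}u_{i+1}(y)\,t .
\]
Since $|u_k(y)|\le2^{-q_k}$ for $k>i$, formula \eqref{eq:taylor} gives
\begin{equation}\label{eq:linear}
\big|2^{m_i-W}u_i(x)-\ell_f(t)\big|\le\sum_{i+2\le k<D}\binom ki2^{W-(k-i)W}\le2^{D-W}.
\end{equation}
Let $E_f$ be the set of $t\in[0,1)$ for which $(f,y+2^{-j-W}t)\in Z'$.

For fixed $t$, Lemma \ref{lem:base} shows that $[f]_{x,q'}$ takes at most $2^{2D^2}$ values on $\mathcal A$. Each of these determines $[f]_{x,m^{(i)}}$. By Lemma \ref{lem:profile}(b) and \eqref{eq:linear}, the set $\{\ell_f(t):t\in E_f\}$ is thus covered by $M=2^{W-2w+2D^2}$ intervals of length $\delta=2^{D+2-W}$.

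Apply Proposition \ref{prop:lines} with $\eta=2^{-2\Lambda}$ and $\theta=2^{-w}$ to the functions $\ell_f$ with $|E_f|\ge\eta$. Since $\log(1/\delta)\le n\le2^\Lambda$, we obtain for every $f\in\mathcal A$
\[
|B(\ell_f)|=O\big(2^{3D^2+5\Lambda-w}\big).
\]
By \eqref{eq:params}, this is at most $\eta$ if $C_0$ is large enough.

Call a pair $(f,x)\in Z'$ \emph{good} if $|E_f|\ge\eta$ and $t\notin B(\ell_f)$. For each $f$ and $y$, the values of $t$ that give a pair in $Z'$ which is not good have measure at most $\eta$. So our random pair is good with probability at least $1-2^\Lambda\eta\ge1-1/n$.

Suppose that $(f,x)$ and $(\tilde f,x)$ are good, and have the same values of $F$ and $Y$. Then $|\ell_f(t)-\ell_{\tilde f}(t)|\le\delta$ by \eqref{eq:linear}. Since $t\notin B(\ell_f)$, the two slopes differ by less than $2^{-w}$. So $v=f-\tilde f$ satisfies $|v_{i+1}(y)|\le2^{-q_{i+1}-w}$, and \eqref{eq:taylor} gives
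\[
|v_{i+1}(x)|\le2^{-q_{i+1}-w}+2^{D-W-q_{i+1}}\le2^{1-q_{i+1}-w}.
\]
Thus, given $(x,F,Y)$, the variable $T_j$ takes at most three values on good pairs. By \eqref{eq:taylor} again, it takes at most $2^{w+D}+1$ values in all. Conditioning on whether the pair is good, we bound the entropy in \eqref{eq:decode} by $1+\log3+(w+D+1)/n=O(1)$.
\end{proof}

\begin{lem}\label{lem:step}
We have $H(\cG_{j-r}\mid\cG_j)\le D\,H(T_j\mid\cG_j)+O(D^2\Lambda)$.
\end{lem}

\begin{proof}
This time write $x=y+2^{-j}t$ with $y\in2^{-j}\Z$ and $t\in[0,1)$, and let $F=[f]_{y,q}$. Consider the polynomial
\[
P(\tau)=2^{q_{i+1}+w}f_{i+1}(y+2^{-j}\tau)=\sum_{i<k<D}\binom k{i+1}2^{q_k+w}f_k(y)\,\tau^{k-i-1}.
\]
We have $\lfloor P(t)\rfloor=T_j$. By \eqref{eq:uniform}, Lemma \ref{lem:interp} applies with $X=(f,y)$ and $X'=(y,F)$. Together with Lemma \ref{lem:base} and the bound $D\le\Lambda$, it gives
\begin{align*}
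H(\lfloor P\rfloor\mid y,F)&\le D\,H(T_j\mid x,F)+O(D^2\Lambda)\\
&\le D\,H(T_j\mid\cG_j)+O(D^2\Lambda).
\end{align*}

Let $q^+$ be obtained from $q$ by adding $w$ to each $q_k$ with $k>i$. This profile has slope at most $j$, and $q^+\ge q(j-r)$ because $w=Dr$. The pair $(F,\lfloor P\rfloor)$ determines $[f]_{y,q^+}$, since the binomial coefficients in $P$ are positive integers. Hence
\[
H(\cG_{j-r}\mid\cG_j)\le H(F\mid\cG_j)+H(\lfloor P\rfloor\mid y,F)+H\big([f]_{x,q^+}\mid x,[f]_{y,q^+}\big).
\]
By Lemma \ref{lem:base}, the first and last terms are at most $2D^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
Let $z(j)=H(Y\mid\cG_j)$. This is a nondecreasing function of $j$ with values in $[0,2W]$. For $j$ as in \eqref{eq:range}, Lemma \ref{lem:slope} gives
\begin{align*}
H(T_j\mid\cG_j)&=H(T_j\mid\cG_j,Y)+I(T_j;Y\mid\cG_j)\\
&\le O(D^2)+z(j)-z(j-w),
\end{align*}
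because $\cG_{j-w}$ determines both $T_j$ and $\cG_j$. So by Lemma \ref{lem:step},
\[
H(\cG_{j-r}\mid\cG_j)\le D\big(z(j)-z(j-w)\big)+O(D^2\Lambda).
\]

Put $b'=b-2W$, and sum this over $j=b',b'-r,b'-2r,\dots$ for as long as $j\ge a+2W$. There are at most $(b-a)/r$ terms. Since $w=Dr$, the differences $z(j)-z(j-w)$ form at most $D$ telescoping sums, each bounded by $2W$. We obtain
\[
H(\cG_{a'}\mid\cG_{b'})\le2D^2W+O\big(D^2\Lambda(b-a)/r\big)
\]
for some $a'\in[a,a+2W]$.

For $j\in[a,b]$, the profiles $p(j)$ and $q(j)$ differ by at most $2W$ in each coordinate. The left side therefore equals $h(a')-h(b')+O(DW)$. By \eqref{eq:lip}, replacing $a',b'$ by $a,b$ costs at most $4D^2W$. This proves \eqref{eq:corner}, and the proposition follows on summing over $i$.
\end{proof}

\section{The analytic case}\label{sec:analytic}

We pass to analytic functions by restricting to a short interval. It must be short enough that a Taylor polynomial of degree below $n^{1/8}$ is accurate to $2^{-n}$, and long enough that the functions remain separated. In this section constants may depend on the family and on $s$.

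\begin{proof}[Proof of Theorem \ref{thm:analytic}]
After increasing $B$, we may assume that $|f^\omega|\le1$. We may also assume that $\dim A>0$. Fix $0<\alpha<\min(s,\dim A)$ and $\epsilon>0$. Let $\mu$ be the measure given by Theorem \ref{thm:frostman}, and let $\mu_x$ be its image under $\omega\mapsto J_x^sf^\omega$.

Let $S_n$ be the set of $(\omega,x)\in\Omega\times[0,1)$ such that the dyadic cube of side $2^{-n}$ containing $J_x^sf^\omega$ has $\mu_x$-measure at least $2^{-(\alpha-\epsilon)n}$. We claim that
\begin{equation}\label{eq:BC}
(\mu\times\Leb)(S_n)\le n^{-2}\quad\text{for all large }n.
\end{equation}
Granting this, the Borel--Cantelli lemma and the mass distribution principle show that the image of $A$ has dimension at least $\alpha-\epsilon$ for almost every $x$. The theorem follows.

Suppose that \eqref{eq:BC} fails for some large $n$. Fix $\beta$ with $\kappa<\beta<1/8$, and put
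\[
j=\lceil n^{1-\beta}\rceil,\qquad D=\lceil3n^\beta\rceil .
\]
There are a dyadic interval $I=[y,y+2^{-j})$ and a compact set $S\subset S_n\cap(\Omega\times I)$ of measure at least $n^{-3}|I|$. Let $P^\omega\in\cP_D$ be the Taylor polynomial at $0$ of $t\mapsto f^\omega(y+2^{-j}t)$. By Cauchy's estimates, the $k$th Taylor coefficient of this function is at most $2^{-jk/2}$ in absolute value. So $P^\omega$ lies in the unit ball. Since $jD\ge3n$, the remainder $R^\omega$ satisfies $|R^\omega_l|\le2^{-n-1}$ on $[0,1]$ for every $l<s$.

Let $\nu$ be the image of $\mu$ under $\omega\mapsto P^\omega$. If $P^\omega$ and $P^{\omega'}$ lie in one dyadic cube of side $2^{-m}$, with $0\le m\le n$, then
\[
\sup_I|f^\omega-f^{\omega'}|\le(D+1)2^{-m}.
\]
By \eqref{eq:tangency}, either $d(\omega,\omega')<2^{-n}$ or
\[
d(\omega,\omega')\le(D+1)2^{-m+B(j+1)(1+n)^\kappa}.
\]
In both cases $d(\omega,\omega')\le2^{-m+o(n)}$, because $\kappa<\beta$. So $\nu$ satisfies \eqref{eq:frostman} with $K=o(n)$.

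Let $Z$ be the image of $S$ under $(\omega,x)\mapsto(P^\omega,2^j(x-y))$. It is compact, and has $\nu\times\Leb$-measure at least $n^{-3}$. For $x=y+2^{-j}t$, the vectors $J_x^sf^\omega$ with $(\omega,x)\in S$ lie in at most $2^{(\alpha-\epsilon)n}$ dyadic cubes of side $2^{-n}$. The vector $J_t^sP^\omega$ is within $2^{-n}$ of the image of $J_x^sf^\omega$ under the map $\operatorname{diag}(2^{-jl})_{l<s}$, which does not increase distances. Hence
\[
\log N_n(J_t^sZ_t)\le(\alpha-\epsilon)n+O(1)\quad\text{for all }t.
\]
On the other hand, Theorem \ref{thm:main} with $L=3\log n$ gives a $t$ for which the left side is at least
\[
\alpha n-o(n)-O\big(n^{(8\beta+2)/3}(\log n)^{1/3}\big)=\alpha n-o(n).
\]
This is a contradiction when $n$ is large.
\end{proof}

\subsection{The case of entire functions}

\begin{proof}[Proof of Corollary \ref{cor:entire}]
The space $\Omega$ is compact, with diameter $1$. Let $g$ be the difference of two of its elements at distance $d>0$, and put $R=(1+\log1/d)^{1/\gamma}$. Then
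\begin{equation}\label{eq:doubling}
d\le\sup_{|z|\le1}|g|\le\sup_{|z|\le8}|g|\le\sum_k8^k\min(d,2^{-k^\gamma})\le2^{O(R)}d .
\end{equation}
By Jensen's formula, $g$ has $N=O(R)$ zeros in $|z|\le4$. Write $g=Pu$, where $P$ is the monic polynomial with these zeros.

We have $|P|\ge1$ on $|z|=8$, and $|P|\le5^N$ on $|z|\le1$. So $|u|\le2^{O(R)}d$ on $|z|\le8$, while $|u|\ge2^{-O(R)}d$ at some point of the closed unit disc. Since $u$ has no zeros in $|z|\le4$, Harnack's inequality gives $|u|\ge2^{-O(R)}d$ on the whole closed unit disc. By Chebyshev's bound for monic polynomials, $\sup_I|P|\ge(|I|/4)^N$ for every interval $I$.

Thus \eqref{eq:tangency} holds with $\kappa=1/\gamma$, and Theorem \ref{thm:analytic} gives the lower bound. By \eqref{eq:doubling} and Cauchy's estimates, $J_x^s$ is H\"older on $\Omega$ with every exponent less than $1$. This gives the upper bound.
\end{proof}

\subsection{The case of power series with restricted digits}

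\begin{proof}[Proof of Corollary \ref{cor:digits}]
Put $f^\omega(\lambda)=\sum\omega_k\lambda^k$. The map $\omega\mapsto f^\omega(\lambda)$ is Lipschitz for the ultrametric $d^{\log1/\lambda}$, which gives the upper bound.

Fix $[\lambda_0,\lambda_1]\subset(0,1)$. If $d(\omega,\omega')=2^{-k}$, then $f^\omega-f^{\omega'}=\lambda^kg$, where $g$ has coefficients in $\Sigma-\Sigma$ and a nonzero constant term. These $g$ form a compact family of nonzero holomorphic functions on the unit disc. So there are an integer $R$ and a constant $c>0$ such that $\max_{l\le R}|g_l(\lambda)|\ge c$ for all such $g$ and all $\lambda\in[\lambda_0,\lambda_1]$.

On a short interval $I=[y,y+\rho]\subset[\lambda_0,\lambda_1]$, the function $g(y+\rho t)$ is therefore within $O(\rho^{R+1})$ of a polynomial of degree at most $R$ and norm at least $c\rho^R$. It follows that there is $c'>0$ with $\sup_I|g|\ge c'|I|^R$ for all subintervals $I$ of $[\lambda_0,\lambda_1]$.

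After an affine change of parameter, \eqref{eq:tangency} thus holds with $\kappa=0$ for the ultrametric $d^{\log1/\lambda_0}$. By Theorem \ref{thm:analytic}, the dimension in question is at least $\min(1,\dim A/\log(1/\lambda_0))$ for almost every $\lambda\in[\lambda_0,\lambda_1]$. Letting the interval range over those with rational endpoints completes the proof.
\end{proof}

\end{document}
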